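\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Xx}{\mathcal{X}}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title{The critical frog model covers a tree in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The frog model visits every vertex of the $d$-ary tree of height $n$ in time $\Theta(n\log n)$ when the particle density is high, and in time $\exp(\Theta(\sqrt n))$ when it is low. We prove that for all large $d$ there is a third regime. At the critical density for recurrence on the infinite tree, the cover time is at least of order $n^2/\log n$ and at most a power of $n$. We also show that the expected number of returns to the root has a square-root singularity at this density.
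\end{abstract}

\maketitle

\section{Introduction}

In the \emph{frog model}, one particle starts awake at the root of a graph, and the other vertices hold sleeping particles. The particles are called frogs. Those at a vertex wake up when it is first visited, and then perform independent simple random walks in discrete time. The visited set is a model for the region reached by an infection. On the lattice, the process is recurrent \cite{TW} and this region has a limiting shape \cite{AMP}.

On the infinite $d$-ary tree, the behavior depends on the density \cite{HJJ1,HJJ2}. Suppose that the numbers of sleeping frogs are i.i.d.\ Poisson with mean $\mu$. Hoffman, Johnson, and Junge proved that there is a critical value $\mu_c=\mu_c(d)\in(0,\infty)$ such that the root is a.s.\ visited finitely often if $\mu<\mu_c$, and a.s.\ infinitely often if $\mu>\mu_c$ \cite[Theorem~1]{HJJ2}. This value has order $d$ \cite{JJ}. When $\mu\ge 5d^2$, the infected region contains a ball of linearly growing radius \cite{HJJshape}.

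Benjamini asked for the \emph{cover time} of the tree of height $n$, the first time by which all of its vertices have been visited. Hermon showed that for fixed $d$ and $\mu$ it is $\Omega(n\log n)$ and $\exp(O(\sqrt n))$ with high probability \cite{Her}. Both bounds are attained \cite{HJJcover}: the first when $\mu$ exceeds a large multiple of $d^2$, and the second when $\mu\le d/100$. The papers \cite{HJJshape} and \cite{HJJcover} ask whether these are the only regimes, and the second also asks what happens at a critical density.

We show that for large $d$ they are not the only regimes. At $\mu=\mu_c$ the cover time is polynomial in $n$, but much larger than $n\log n$.

\subsection*{Notation}
We write $\TT_d$ for the infinite rooted $d$-ary tree and $\TT_d^n$ for its levels $0,\dots,n$. The \emph{depth} of a vertex is its distance from the root, and its \emph{height} is its distance from the leaves. The subtree consisting of $v$ and its descendants is $T(v)$, and $T_r(v)$ is the set of descendants at distance $r$ from $v$. A frog is \emph{born} at the vertex where it starts. The cover time of $\TT_d^n$ is $\Cc_n$. We put
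\[
m=\frac{\mu}{d+1},
\]
and $P_y$ denotes a $\Poi(y)$ random variable independent of everything else.

\subsection*{Results}

\begin{theorem}\label{thm:cover}
There exists $d_0$ such that the following holds for all $d\ge d_0$. If $\mu=\mu_c(d)$, then for some $C$ depending only on $d$,
\[
\lim_{n\to\infty}\P\Bigl[\frac{n^2}{C\log n}\le \Cc_n\le n^C\Bigr]=1.
\]
\end{theorem}

The upper bound is the main point. By monotonicity it holds for all $\mu\ge\mu_c$. Our analysis also gives a critical exponent on the infinite tree.

\begin{theorem}\label{thm:cusp}
Let $V(\mu)$ be the expected number of frogs that arrive at the root of $\TT_d$, when frogs are stopped on arriving there. For $d\ge d_0$, we have $V(\mu)=\infty$ if $\mu>\mu_c$, while $V(\mu_c)<\infty$ and
\[
V(\mu_c)-V(\mu)=\Theta\bigl(\sqrt{\mu_c-\mu}\,\bigr)\qquad\text{as }\mu\uparrow\mu_c.
\]
\end{theorem}

A jump accompanied by a square-root singularity is familiar from bootstrap percolation on trees \cite{CLR}.

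As in \cite{HJJ1,HJJ2,JJ,HJJshape}, we iterate an operator $\Aa$ that describes a subtree in terms of its children. Those papers first replace the model by a smaller one with nonbacktracking frogs. At $\mu_c$ we cannot afford any such loss, so our operator is exact. It acts on laws of \emph{response functions}, which record how many frogs leave a subtree as a function of how many enter it. We show that at $\mu_c$ it has a fixed point near which it behaves like the map $x\mapsto x+\kappa x^2$, with $\kappa>0$. The derivative estimates needed for this come from a leave-one-out argument, of a kind used in learning theory \cite{HLW}.

An orbit that passes close to this fixed point can spend any prescribed number of steps there before growing large. Hence a subtree of any height $k$ can send out many frogs, by making use of its leaves. The remaining difficulty is that this might take a very long time. We show with Russo's formula \cite{Rus} that an orbit at distance $\epsilon$ from the fixed point can be continued for order $1/\epsilon$ levels at the price of a constant factor in time. Only $O(\log k)$ such steps are needed, which gives a polynomial bound.

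\subsection*{Questions}
We need $d$ to be large, most importantly to show that $\kappa>0$.

\begin{question}
Do Theorems~\ref{thm:cover} and~\ref{thm:cusp} hold for every $d\ge2$?
\end{question}

Our proof also does not identify the power of $n$.

\begin{question}
At $\mu_c$, does $\log\Cc_n/\log n$ converge? If so, does the limit tend to $3$ as $d\to\infty$?
\end{question}

The value $3$ is suggested by a formal expansion at $d=\infty$, which we have not justified.

\section{Response functions}

We use two constructions of the frog model. In the \emph{path construction}, each frog carries its own walk. In the \emph{stack construction} \cite{DF}, each vertex carries an i.i.d.\ sequence of uniformly chosen neighbors, and the $j$th frog to leave it goes to the $j$th of these. The frog counts have the same law in both. Once the stacks are fixed, adding frogs or making them arrive earlier can only increase the number of departures from each vertex by each time. The total number of departures does not depend on the timing.

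\subsection{The operator $\Aa$}
Fix a nonroot vertex $v$. We say that a frog \emph{exits} when it steps from $v$ to its parent, and we then remove it. The \emph{response} of $T(v)$ is the function $R$ such that $R(i)$ is the total number of exits when $i$ frogs are placed at $v$ at time $0$. More generally, a response is any nondecreasing function $R$ from the nonnegative integers to themselves with $R(0)=0$ and
\[
\size(R):=\sup_{i\ge0}\bigl(R(i)-i/10\bigr)<\infty .
\]
(The response of an infinite subtree need not be of this kind.)

Suppose that the children of $v$ have responses $R_1,\dots,R_d$. Let $N\sim\Poi(\mu)$ be the number of frogs born at $v$, which we call \emph{natives}. Let $I_c(D)$ count how many of the first $D$ entries of the stack at $v$ point to neighbor $c$, where $c=0$ is the parent. When $i\ge1$ frogs are placed at $v$, the number of departures from $v$ is the least solution of
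\begin{equation}\label{eq:D}
D=i+N+\sum_{c=1}^d R_c(I_c(D)),
\end{equation}
and the response of $v$ is $R_v(i)=I_0(D)$. Since $\sum_c I_c(D)\le D$,
\begin{equation}\label{eq:Dbound}
D\le \frac{10}9\Bigl(i+N+\sum_{c=1}^d\size(R_c)\Bigr).
\end{equation}
In particular, $R_v$ has finite size a.s.\ when $d$ is large. We define $\Aa\pi$ to be the law of $R_v$ when $R_1,\dots,R_d$ are i.i.d.\ with law $\pi$.

Let $\pi_\theta$ be the law of the response that equals a single $\Poi(\theta)$ variable at all $i\ge1$. Let $\Mm_k^\theta$ be a subtree of height $k$ whose leaves are modified as follows. A leaf absorbs every frog that arrives. It holds $\Poi(\theta)$ sleeping frogs, which step to its parent once it has been visited. The response of $\Mm_k^\theta$ has law $\Aa^k\pi_\theta$. If $\theta\le\mu$, then an ordinary subtree of height $k$ produces at least as many exits as $\Mm_k^\theta$ by every time. The response of an infinite subtree is the increasing limit of the responses of $\Mm_k^0$.

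\subsection{Coverage laws}\label{sec:coverage}
We call $\pi$ a \emph{coverage law} if it is the law of $R(i)=|E_1\cup\dots\cup E_i|$ for an exchangeable sequence of finite random subsets of $[0,1]$. The laws $\pi_\theta$ are coverage laws, and so are mixtures of coverage laws. So is the law of the response of an ordinary subtree, if it is finite. To see this, give the frogs random labels in the path construction, and let $E_j$ consist of those that exit when only the $j$th entering frog is used.

When the children have coverage laws, there is another way to generate the departures from $v$. By de Finetti's theorem, the sets of child $c$ are i.i.d.\ given a random distribution $Q_c$. We use two kinds of \emph{tokens}: the frogs that start at $v$, which we call \emph{sources}, and the pairs $(c,y)$ with $y\in[0,1]$. Each token independently chooses a uniform neighbor of $v$. If it chooses child $c$, it also draws a set from $Q_c$, and it points to the tokens $(c,y)$ with $y$ in that set. A token is \emph{released} if it can be reached from a source by following pointers.

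Revealing the released tokens one at a time shows that their numbers in each direction have the same joint law as the departures in \eqref{eq:D}. In this description the sources are exchangeable, and the released set is a union over the sources. It follows that $\Aa$ preserves coverage laws.

\subsection{A criterion for rapid spread}
For a nonroot vertex $v$ and $x\in T(v)$, let $\tau_v(x)$ be the time at which $x$ is visited if the frogs at $v$ are woken at time $0$ and frogs are removed on exiting $T(v)$. The following is proved in Appendix~\ref{sec:appendix}.

\begin{proposition}\label{prop:spread}
There is an absolute constant $\delta>0$ such that the following holds on $\TT_d$ and on $\TT_d^n$, for all large $d$ and all $m\ge1/4$. Let $L\ge1$, and suppose that
\begin{equation}\label{eq:step}
\P[\tau_v(v')\le L]\ge1-\delta\quad\text{for every nonroot $v$ and every child $v'$ of $v$.}
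\end{equation}
Then $\P[\tau_v(x)\le 8L\dist(v,x)]\ge1/2$ for every nonroot $v$ and every $x\in T(v)$.
\end{proposition}

We fix, once and for all, a constant $B\ge3$ with $3e^{-B}\le\delta$.

\section{The operator $\Aa$ for large $d$}\label{sec:large}

In this section we show that $\Aa$ is close to a one-dimensional map, together with its first two derivatives. Here and in Section~\ref{sec:fixed}, we assume that $d$ is large and $1/4\le m\le1/2$. Constants are absolute, and $o(1)$ refers to $d\to\infty$.

A \emph{string} is an initial segment $s=(s(1),\dots,s(i))$ of a response, with $i\ge1$. We write $|s|=i$ and $r(s)=s(i)$. For a signed measure $\nu$ on responses, let $\nu(s)$ be the mass of the responses that begin with $s$, and set
\[
\|\nu\|=\sum_s e^{r(s)-2|s|}\,|\nu(s)|.
\]
Let $\Xx$ be the Banach space of consistent families $(\nu(s))$ with total mass zero and finite norm. Put $\lambda(\nu)=\int R(1)\,d\nu$. We work in the convex set $\Kk$ of coverage laws satisfying
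\[
\E\size(R)\le B+2\qquad\text{and}\qquad \E e^{\size(R)}\le M,
\]
where the absolute constant $M$ is chosen below.

\subsection{The mean-field limit}
We will repeatedly use the following system, for $0\le k\le3$. Children $k+1,\dots,d$ of $v$ have independent responses with law $\pi\in\Kk$. The parent and children $1,\dots,k$ are \emph{sinks}, numbered $0,\dots,k$, which return no frogs. We start with the $N$ natives and $j$ \emph{extra} frogs at $v$. Let $O_a(j)$ be the number of arrivals at sink $a$, and let $O(j)=\sum_aO_a(j)$. In the token description, an extra frog is \emph{relevant} if it leads to an arrival to which no native leads.

\begin{lemma}\label{lem:moment}
For every $A\ge1$ there is a constant $C_A$, not depending on $M$, such that for large $d$ the following holds. For any $l\le3$ specified extra frogs (possibly none),
\[
\E\bigl[e^{AO(j)};\ \text{all $l$ of them are relevant}\bigr]\le C_A\,d^{-l}e^{j/100}.
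\]
\end{lemma}

\begin{proof}
First let $l=0$. The bound \eqref{eq:Dbound} on the number of departures does not involve the stack, and each entry of the stack points to a sink with probability at most $4/(d+1)$. So with $b=5e^A$,
\[
\E e^{AO(j)}\le \E\exp\Bigl(\frac bd\Bigl(j+N+\sum_c\size(R_c)\Bigr)\Bigr).
\]
For large $d$ we have $\E e^{bN/d}\le e^{2b}$ and $\E e^{b\size(R_c)/d}\le1+b(B+3)/d$. The claim follows.

Now let $l\ge1$, and consider the $N+l$ sources made up of the natives and the specified frogs. Call one of them \emph{rare} if it leads to an arrival to which at most $l$ of them lead. There are at most $lO(j)$ rare sources, and a specified frog that is relevant is rare. Since $O(j)$ is symmetric in these sources, exchangeability bounds the expectation by
\[
\E\frac{(lO(j))^le^{AO(j)}}{(N+1)\cdots(N+l)}\le \mu^{-l}\,\E\bigl[(lO(j-l))^le^{AO(j-l)}\bigr].
\]
The inequality uses $\P[N=q]/((q+1)\cdots(q+l))=\mu^{-l}\P[N=q+l]$. Now apply the case $l=0$.
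\end{proof}

With $k=0$ we have $R_v(i)=O_0(i)$, so the lemma bounds $\E e^{\size(R_v)}$ by a constant not depending on $M$. We take $M$ larger than this constant. We also take it so large that $\Kk$ contains $\pi_\theta$ for $\theta\le B$, as well as the law $\pi^+$ of the response equal to $P_1+1$ at all $i\ge1$.

For $\pi\in\Kk$ let $g(y)=y-\E R(P_y)$. The mean of a coverage response is concave in $i$, so $g$ is convex. Also $g(0)=0$ and $0.9y-B-2\le g(y)\le y$. Hence $g(y)=m$ has a unique positive solution $X_\pi(m)$. By convexity, $g(y)\le my/X_\pi(m)$ to its left and $g(y)\ge my/X_\pi(m)$ to its right. So the solution is stable under small changes of $g$, uniformly in $\pi$.

\begin{lemma}\label{lem:LLN}
Fix $x\in[0,1]$. Uniformly in $\pi\in\Kk$, the joint law of the variables $O_a(0)$ and $O_a(\lfloor xd\rfloor)$ is within $o(1)$ in total variation of that of independent rate-one Poisson processes, one for each sink, evaluated at $X_\pi(m)$ and $X_\pi(m+x)$. Moreover, with $X=X_\pi(m)$,
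\[
\|\Aa\pi-\pi_X\|=o(1)\qquad\text{and}\qquad \int\size(R)\,d\Aa\pi=X+o(1).
\]
\end{lemma}

\begin{proof}
Generate the stack at $v$ by merging independent rate-one Poisson processes $\Pi_0,\dots,\Pi_d$, one for each neighbor. The departures end at the first $y$ for which
\[
N+j+\sum_{c>k}R_c(\Pi_c(y))-\sum_{c=0}^d\Pi_c(y)=0.
\]
Both sums are monotone in $y$ and have independent terms of bounded variance. So the left side, divided by $d$, is within $o(1)$ of $m+j/d-g(y)$ in probability, uniformly on bounded intervals. The departures therefore end at $X_\pi(m+j/d)+o(1)$, which proves the first claim.

By Lemma~\ref{lem:moment}, any fixed number of extra frogs are all irrelevant with probability $1-o(1)$. Hence $\Aa\pi(s)=\pi_X(s)+o(1)$ for each string $s$. The same lemma with $A=2$ gives the uniform integrability needed for the last two claims.
\end{proof}

Let $\phi(\lambda)=X_{\pi_\lambda}(m)$ be the positive solution of
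\[
X=m+\lambda(1-e^{-X}).
\]
The function $\phi$ is increasing, $\phi(\lambda)\le\lambda+m$, and $\phi(\lambda)>\lambda$ if and only if $\lambda e^{-\lambda}<m$. When $m=1/e$, its only fixed point is $1$, and differentiation gives
\begin{equation}\label{eq:phi}
\phi'(1)=1,\qquad \phi''(1)=\frac1{e-1},\qquad \frac{\partial\phi}{\partial m}(1)=\sigma:=\frac1{1-1/e}.
\end{equation}
Applying Lemma~\ref{lem:LLN} inductively yields the following.

\begin{corollary}\label{cor:scalar}
Let $\lambda_k=\lambda(\Aa^k\pi_\theta)$ and $k\geq1$. If $\lambda_0,\dots,\lambda_{k-1}\le B$, then $\Aa^k\pi_\theta\in\Kk$, and uniformly in $k$ and $\theta$,
\[
\|\Aa^k\pi_\theta-\pi_{\lambda_k}\|=o(1)\qquad\text{and}\qquad\lambda_k=\phi(\lambda_{k-1})+o(1).
\]
\end{corollary}

\subsection{Derivatives of $\Aa$}
The map $\Aa$ is a polynomial in $\pi$. For a string $s$, let $\bar s$ be the response that begins with $s$ and is constant afterwards. Let $s^-$ be the response obtained in the same way after deleting the last entry of $s$, with $s^-=0$ if $|s|=1$. Let $\Delta(s_1,\dots,s_k)$ be the $k$-fold difference of the law of $R_v$, in which the response of child $a$ is switched from $s_a^-$ to $\bar s_a$ for $a=1,\dots,k$, and the other children have law $\pi$. Each child receives finitely many frogs, so by telescoping, the $k$th derivative of $\Aa$ at $\pi$ is
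\begin{equation}\label{eq:deriv}
\Aa^{(k)}_\pi(\nu_1,\dots,\nu_k)=\frac{d!}{(d-k)!}\sum_{s_1,\dots,s_k}\nu_1(s_1)\cdots\nu_k(s_k)\,\Delta(s_1,\dots,s_k).
\end{equation}

\begin{lemma}\label{lem:deriv}
For $\pi\in\Kk$ and $1\le k\le3$,
\begin{equation}\label{eq:kernel}
\sum_u e^{2r(u)-|u|}\,|\Delta(s_1,\dots,s_k)(u)|\le Cd^{-k}\prod_{a=1}^k e^{r(s_a)/2-3|s_a|},
\end{equation}
where the sum is over strings. In particular, $\Aa_\pi^{(k)}$ is a $k$-linear map on $\Xx$ of norm at most $C$.
\end{lemma}

\begin{proof}
Fix the length $i$ of $u$, and write $r_a=r(s_a)$. Treat children $1,\dots,k$ as sinks, and use $j=i+r_1+\dots+r_k$ extra frogs. Of these, $i$ are the frogs entering $v$, and $r_a$ are the frogs that child $a$ may return. All $2^k$ systems are realized together by releasing the frogs of child $a$ as the arrivals at sink $a$ dictate.

Switching child $a$ has no effect on $(R_v(1),\dots,R_v(i))$ unless one of its frogs is relevant and $O(j)\ge|s_a|$. So the $k$-fold difference vanishes unless both hold for every $a$. We also have $R_v(i)\le O(j)$ in all the systems. Bound the indicator of $O(j)\ge|s_a|$ by $e^{3O(j)-3|s_a|}$, sum over the choice of a relevant frog for each child, and apply Lemma~\ref{lem:moment}. The strings of length $i$ then contribute at most
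\[
Cd^{-k}e^{-i+i/100}\prod_a r_ae^{r_a/100-3|s_a|}.
\]
Summing over $i$ completes the proof.
\end{proof}

Define $\zeta=\pi^+-\pi_1\in\Xx$, and let $\alpha$ be the bounded linear functional
\[
\alpha(\nu)=\sigma\int\E R(P_1)\,d\nu(R).
\]
Then $\alpha(\zeta)=\lambda(\zeta)=1$ and $\alpha(\pi_X)=X$.

\begin{lemma}\label{lem:limit}
Suppose that $d\to\infty$, that $m\to1/e$, and that $\pi\in\Kk$ satisfies $\|\pi-\pi_1\|\to0$. Then
\begin{enumerate}
\item[(i)] $\Aa'_\pi$ converges in operator norm to the projection $\nu\mapsto\alpha(\nu)\zeta$;
\item[(ii)] $d\,\partial_\mu\Aa\pi\to\sigma\zeta$ in norm;
\item[(iii)] $\alpha(\Aa''_\pi(\zeta,\zeta))\to1/(e-1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Compare the weights on the two sides of \eqref{eq:kernel} with those in the norm. Outside finite sets of strings $s$ and $u$, the contribution to the operator norm is uniformly small. So it suffices to fix a bounded response $R_1$ for child $1$ and a string $u$. We must show that changing the response of this child from $0$ to $R_1$ changes the probability of $u$ by $(\sigma\E R_1(P_1)\zeta(u)+o(1))/d$.

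Use the coupling of the previous proof. By Lemma~\ref{lem:moment}, two extra frogs are relevant with probability $O(d^{-2})$. Otherwise, the change has an effect only if the one relevant frog belongs to child $1$. If it is the $l$th frog of this child, it is released exactly when $l\le R_1(O_1(0))$. In that case the response of $v$ changes from one constant string to another. Let $f(q)$ be the indicator that the constant string $(q,\dots,q)$ equals $u$, and set
\[
G(j)=\E\bigl[R_1(O_1(0))\bigl(f(O_0(j))-f(O_0(0))\bigr)\bigr].
\]
By exchangeability, the change in the probability of $u$ is $G(1)+O(d^{-2})$.

Among $j=\lfloor xd\rfloor$ extra frogs, the expected number of relevant pairs is $O(x^2)$. Hence $G(j)=jG(1)+O(x^2)$. On the other hand, Lemma~\ref{lem:LLN} gives
\[
G(j)\to\E R_1(P_1)\,\bigl(\E f(P_X)-\E f(P_1)\bigr),\qquad X=1+\sigma x+O(x^2).
\]
Dividing by $x$ and letting $x\to0$ shows that $d\,G(1)\to\sigma\E R_1(P_1)\zeta(u)$.

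(ii) The derivative in $\mu$ is the effect of one more frog at $v$. The same argument applies, with $R_1(O_1(0))$ replaced by $1$.

(iii) Let $\psi(\theta)=\alpha(\Aa((1-\theta)\pi+\theta\pi^+))$ for $\theta\in[0,1]$. By Lemma~\ref{lem:LLN}, $\psi(\theta)$ converges uniformly to $\phi(1+\theta)$ evaluated at $m=1/e$. By Lemma~\ref{lem:deriv}, $\psi'''$ is uniformly bounded. Hence $\psi''(0)\to\phi''(1)$. Since $\pi^+-\pi\to\zeta$, the claim follows from \eqref{eq:phi}.
\end{proof}

\section{The critical fixed point}\label{sec:fixed}

We now locate $\mu_c$ in terms of $\Aa$ and describe the orbits at that density. Say that $\mu$ \emph{escapes} if $\lambda(\Aa^k\pi_0)>B$ for some $k$.

\begin{lemma}\label{lem:critical}
For large $d$, the density $\mu$ escapes if and only if $\mu>\mu_c$, and $\mu_c/(d+1)=1/e+o(1)$. At $\mu=\mu_c$, the response of an infinite subtree has a law $\pi^*\in\Kk$. It satisfies $\Aa\pi^*=\pi^*$ and $\|\pi^*-\pi_1\|=o(1)$, and $\Aa^k\pi_0\to\pi^*$ in norm as $k\to\infty$.
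\end{lemma}

\begin{proof}
Suppose that $\mu$ escapes, and consider the first $k$ with $\lambda_k>B$. Note that $\phi(B)>B$. Apply Lemma~\ref{lem:LLN} to $\Aa^k\pi_0$ with one child as a sink. That child is visited with probability at least $1-2e^{-B}$, so \eqref{eq:step} holds on $\TT_d$ for some $L$. By Proposition~\ref{prop:spread}, waking $v$ leads to a visited fraction of $T_j(v)$ with mean at least $1/2$. This fraction decreases in $j$, so with positive probability it stays bounded away from zero. By Lemmas~\ref{lem:explore} and~\ref{lem:walk}, infinitely many frogs then exit. Hence the model is not a.s.\ transient, and $\mu\ge\mu_c$.

Suppose that $\mu$ does not escape. By Corollary~\ref{cor:scalar}, the probability that $R(1)=0$ under $\Aa^k\pi_0$ is at least $e^{-B}/2$ for every $k$. So with positive probability no frog ever returns to the root of $\TT_d$, and $\mu\le\mu_c$.

By Corollary~\ref{cor:scalar}, for large $d$ any fixed $m>1/e$ escapes and any fixed $m<1/e$ does not. This gives the asymptotics of $\mu_c$. Each $\lambda_k$ is continuous in $\mu$, so escape is an open condition. Hence $\mu_c$ does not escape.

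At $\mu_c$, the responses of $\Mm_k^0$ increase to the response of the infinite subtree, and their laws lie in $\Kk$. So $\pi^*\in\Kk$, the convergence holds in norm by dominated convergence, and $\pi^*$ is fixed by $\Aa$. Finally, $\lambda^*=\lambda(\pi^*)$ satisfies $\phi(\lambda^*)=\lambda^*+o(1)$, which forces $\lambda^*=1+o(1)$.
\end{proof}

From now on $\mu=\mu_c$ unless we say otherwise. By Lemma~\ref{lem:limit}, $\Ll=\Aa'_{\pi^*}$ is within $o(1)$ of a fixed rank-one projection. An isolated simple eigenvalue and its spectral projection depend continuously on the operator \cite[Section~IV.3]{Kato}. Hence there are a real number $\rho=1+o(1)$, a vector $\zeta^*=\zeta+o(1)$, and a functional $h=\alpha+o(1)$ such that
\[
\Ll\zeta^*=\rho\zeta^*,\qquad h\circ\Ll=\rho h,\qquad h(\zeta^*)=1,
\]
and $\Ll$ has norm $o(1)$ on the kernel of $h$.

For $\pi\in\Kk$, write
\[
\pi=\pi^*+x\zeta^*+w,\qquad \Aa\pi=\pi^*+x'\zeta^*+w',\qquad h(w)=h(w')=0.
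\]
We expand $\Aa$ to second order, using Lemmas~\ref{lem:deriv} and~\ref{lem:limit}. The coefficient of $x^2$ in $x'$ is $\frac1{2(e-1)}+o(1)$, which lies between $1/4$ and $1/3$. So there is an absolute constant $\eta>0$ such that whenever $\|\pi-\pi^*\|\le\eta$,
\begin{gather}
\frac{x^2}5-C\|w\|^2\le x'-\rho x\le\frac{x^2}2+C\|w\|^2,\label{eq:x}\\
\|w'\|\le\frac{\|w\|}{10}+Cx^2.\label{eq:w}
\end{gather}

\begin{lemma}\label{lem:rho}
We have $\rho=1$.
\end{lemma}

\begin{proof}
Suppose that $\rho<1$. Measure distance from $\pi^*$ by $|x|+\|w\|$. By \eqref{eq:x} and \eqref{eq:w}, $\Aa$ maps the part of $\Kk$ in a small ball into a strictly smaller ball. By Lemma~\ref{lem:limit}(ii), the operator at a slightly larger density maps this set into itself. The orbit of $\pi_0$ at that density also enters the ball, by continuity. So a density above $\mu_c$ fails to escape, contradicting Lemma~\ref{lem:critical}.

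Suppose that $\rho>1$, and let $x_k,w_k$ be the coordinates of $\Aa^k\pi_0$, which tend to zero. In an infinite subtree, a vertex $k$ levels below the top is visited with probability at least $(1-e^{-m})^k\ge5^{-k}$. Each frog born there exits with probability $d^{-k-1}$, and these frogs are absent from $\Mm_k^0$. Hence
\begin{equation}\label{eq:slow}
\lambda(\pi^*)-\lambda(\Aa^k\pi_0)\ge5^{-k}/4.
\end{equation}
If $|x_k|\ge\|w_k\|$ for some large $k$, then \eqref{eq:x} and \eqref{eq:w} give $|x_{k+1}|\ge|x_k|\ge\|w_{k+1}\|$. This persists, which is impossible since $x_k\ne0$ by \eqref{eq:slow}. So $|x_k|<\|w_k\|$ for all large $k$. But then $\|w_{k+1}\|\le\|w_k\|/9$ for all large $k$, contradicting \eqref{eq:slow}.
\end{proof}

\begin{proposition}\label{prop:orbits}
We have $\|\Aa^k\pi_0-\pi^*\|\le C/(1+k)$ for all $k$. For every $K\ge0$ there is $\theta\in[0,B]$ such that $\lambda(\Aa^K\pi_\theta)=B$ and, for all $k\le K$,
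\[
\lambda(\Aa^k\pi_\theta)\le B,\qquad\Aa^k\pi_\theta\in\Kk,\qquad \|\Aa^k\pi_\theta-\pi^*\|\le\frac C{1+\min(k,K-k)}.
\]
\end{proposition}

\begin{proof}
Let $\lambda_k=\lambda(\Aa^k\pi_\theta)$, which is continuous in $\theta$. The maximum of $\lambda_0,\dots,\lambda_K$ is less than $B$ when $\theta=0$ and at least $B$ when $\theta=B$. Choose $\theta$ so that it equals $B$. Corollary~\ref{cor:scalar} applies for all $k\le K$. Since $\phi(B)>B$, the maximum is attained at $k=K$.

Outside any fixed neighborhood of $1$, the function $\phi(\lambda)-\lambda$ is bounded below on $[0,B]$ by a positive constant, for large $d$. Since $\phi$ is increasing, $\lambda_k$ lies in this neighborhood for all $k\in[C,K-C]$. So we may assume that $\|\Aa^k\pi_\theta-\pi^*\|\le\eta$ in this range.

Put $H=x-C_1\|w\|^2$, and define $H'$ from $x'$ and $w'$ in the same way. Choose $C_1$ large and then decrease $\eta$ if necessary. Then $|H|\le1$, and \eqref{eq:x} and \eqref{eq:w} give
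\[
H'\ge H+\frac{x^2+\|w\|^2}{10}\ge H+\frac{H^2}{20},\qquad \|w'\|\le\frac{\|w\|}2+CH^2.
\]
By the first inequality, $1/H$ decreases by at least $1/21$ at each step at which $H$ keeps its sign. Looking backward when $H$ is negative and forward when it is positive, we find that $|H|\le C/(1+\min(k,K-k))$ at step $k$. The second inequality gives the same bound for $\|w\|$, and hence for $|x|$. For the remaining values of $k$, the bound holds because $\Kk$ is bounded. The same argument with $\theta=0$ and $K=\infty$ proves the first claim.
\end{proof}

\section{The time taken by a response}\label{sec:time}

Proposition~\ref{prop:orbits} says that $\Mm_K^\theta$ has a large response. In this section we show that it delivers this response in polynomial time. From here on $d$ is fixed and large, and constants may depend on it.

A \emph{machine} is one of the subtrees $\Mm_k^\theta$, or a random tree built from these by taking mixtures and by attaching $d$ machines to a new top vertex. We write $\Aa\Mm$ for the result of attaching $d$ independent copies of $\Mm$. We write $\Mm\le\Mm'$ if the two are coupled so that, for every input, $\Mm'$ has at least as many exits by every time. Let $t(i)$ be the time of the last exit when $i$ frogs are placed at the top at time $0$, with $t(i)=0$ if there is none. Define
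\[
U=\sum_{i\ge1}e^{-i}t(i)\qquad\text{and}\qquad\Gamma(\Mm)=\E\bigl[e^{\size(R)/2}\,U\bigr].
\]

\begin{proposition}\label{prop:time}
With $\theta$ as in Proposition~\ref{prop:orbits}, $\Gamma(\Mm_K^\theta)\le C(1+K)^C$.
\end{proposition}

We will deduce this from the following lemma. The idea is to turn copies of $\Mm$ into copies of $\Mm'$ one at a time. When such a change creates a new exit at the top, its time can be bounded by a sum of $j$ terms along one path. The expected weight of these changes is $O(\epsilon)$, and $j\epsilon$ is bounded.

\begin{lemma}\label{lem:block}
There are $c,C>0$ such that the following hold.
\begin{enumerate}
\item[(i)] If the response law of $\Mm$ is in $\Kk$, then $\Gamma(\Aa\Mm)\le C(1+\Gamma(\Mm))$.
\item[(ii)] Let $\Mm\le\Mm'$ have response laws in $\Kk$, both within distance $\epsilon$ of $\pi^*$. If $1\le j\le c/\epsilon$, then
\[
\Gamma(\Aa^j\Mm')\le C\Bigl(1+\Gamma(\Mm')+\max_{0\le l\le j}\Gamma(\Aa^l\Mm)\Bigr).
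\]
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (ii), and obtain (i) along the way. For $z\in[0,1]$, let $\Mm(z)$ be $\Mm'$ with probability $z$ and $\Mm$ otherwise. Let $\pi^{(l)}$ be the response law of $\Aa^l\Mm(z)$, and put $\Gamma_l(z)=\Gamma(\Aa^l\Mm(z))$.

By Lemma~\ref{lem:rho}, $\Ll$ has norm $1$ for the equivalent norm $|x|+\|w\|$. By Lemma~\ref{lem:deriv}, if $c$ is small, then for $l\le j$ the laws $\pi^{(l)}$ stay within $C\epsilon$ of $\pi^*$, and hence in $\Kk$. Also $\|\Aa'_{\pi^{(l)}}-\Ll\|\le C\epsilon$. Therefore
\begin{equation}\label{eq:product}
\bigl\|\Aa'_{\pi^{(l'-1)}}\cdots\Aa'_{\pi^{(l)}}\bigr\|\le C\qquad\text{for }0\le l\le l'\le j.
\end{equation}

The tree $\Aa^j\Mm(z)$ has $d^j$ machines at its bottom. Fix one of them, with top vertex $v_0$, and let $v_0,v_1,\dots,v_j$ be the path to the top of the tree. The children of $v_l$ other than $v_{l-1}$ are its \emph{side children}. Consider the two versions of the tree in which the machine at $v_0$ is $\Mm$ and $\Mm'$, and mark quantities in the second with primes. Let $R_l\le R_l'$ be the responses at $v_l$. Let $i_l$ be the first index at which they differ, or $\infty$ if there is none. With $f=e^{\size(R_j)/2}U$ evaluated at the top, Russo's formula gives
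\begin{equation}\label{eq:russo}
\frac{d}{dz}\Gamma_j(z)=d^j\,\E[f'-f].
\end{equation}

\emph{Step 1: counts along the path.} Define
\[
W(R)=\sum_{i\ge0}e^{R(i)/4-3i}.
\]
Then $1\le W(R)\le Ce^{\size(R)/4}$ and $R(i)\le12i+4\log W(R)$. For the stack at $v_l$, let $F_l=\max_c\sup_{D\geq0}(I_c(D)-D/5000)$. When $d$ is large, $\exp(300(I_c(D)-D/5000))$ is a supermartingale in $D$, so $\E e^{250F_l}<\infty$. For $1\le l\le j$, set
\[
Y_l=\widetilde Y_l+\log W(R'_{l-1}),\qquad \widetilde Y_l=N_{v_l}+5000F_l+\sum_c\size(R_c),\qquad c_l=1+\sum_cU_c,
\]
where the sums are over the side children of $v_l$. The variables $\widetilde Y_l$ and $c_l$ are independent of the subtree at $v_{l-1}$, and
\begin{equation}\label{eq:local}
\E e^{\widetilde Y_l/20}\le C,\qquad \E\bigl[c_l\,e^{\widetilde Y_l/20}\bigr]\le C(1+\Gamma_{l-1}(z)).
\end{equation}
If $i$ frogs enter $v_l$ in the primed tree, then \eqref{eq:D} gives
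\[
D\le i+N_{v_l}+\sum_c\size(R_c)+\frac D{10}+12\Bigl(\frac D{5000}+F_l\Bigr)+4\log W(R'_{l-1}).
\]
It follows that
\begin{equation}\label{eq:count}
D\le5(i+Y_l)\qquad\text{and}\qquad I_c(D)\le\frac{i+Y_l}{1000}\quad\text{for every neighbor }c.
\end{equation}
If the responses at $v_l$ differ at $i$, then those at $v_{l-1}$ must differ at or before the number of frogs that $v_{l-1}$ receives in the primed tree. Hence
\begin{equation}\label{eq:index}
i_{l-1}\le(i_l+Y_l)/1000.
\end{equation}

\emph{Step 2: a bound on $f'-f$.} Place $i$ frogs at $v_j$ in the primed tree. Slow the process down so that one frog on $v_1,\dots,v_j$ moves at a time. When a frog enters a side subtree or the machine at $v_0$ as its $q$th entrant, wait for the time $t(q)$ of that subtree, by which the resulting exits have all occurred. The actual process is at least as fast as this one. A subtree that receives $I$ frogs causes a total wait of at most $\sum_{q\le I}t(q)\le e^IU$.

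Iterating \eqref{eq:count} shows that each child of $v_l$ receives at most
\[
J_l=\frac i{1000}+\sum_{l'=l}^j1000^{l-l'-1}Y_{l'}
\]
frogs, and that there are at most $5000J_l$ departures from $v_l$. By convexity,
\[
e^{J_l}\le e^{i/1000}Z_l,\qquad\text{where }Z_l=\sum_{l'=l}^j2^{l-l'}e^{Y_{l'}/500}.
\]
Writing $U_0'$ for the value of $U$ for the machine $\Mm'$ at $v_0$, we conclude that
\[
t'(i)\le Ce^{i/1000}S,\qquad\text{where }S=U_0'Z_1+\sum_{l=1}^jc_lZ_l.
\]
By \eqref{eq:count} we also have $\size(R_j')\le Y_j/1000$, so $f'\le Ce^{Y_j/2000}S$. Taking $j=1$ and $\Mm'=\Mm$ and using \eqref{eq:local} proves (i). In particular, all the $\Gamma_l(z)$ are finite when $\Gamma(\Mm)$ and $\Gamma(\Mm')$ are.

For $i<i_j$, the two trees have the same number of exits, so $t'(i)\le t(i)$. If $R_j$ and $R_j'$ have equal sizes, then only the indices $i\ge i_j$ can contribute positively to $f'-f$. If not, then $R'_j(i)>i/10$ for some $i\ge i_j$, and \eqref{eq:count} gives $i_j\le Y_j/99$. In both cases,
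\begin{equation}\label{eq:change}
f'-f\le Ce^{-i_j/2}e^{Y_j/100}S.
\end{equation}

\emph{Step 3: carrying a difference up the path.} Define
\[
\omega_l=e^{-3i_l}W(R_l')\quad(l\ge0),\qquad \omega_l^+=e^{-i_l/2}e^{Y_l/1000}\quad(l\ge1).
\]
By \eqref{eq:index},
\begin{equation}\label{eq:crude}
\omega_l^+\,e^{Y_l/50}\le\omega_{l-1}\,e^{\widetilde Y_l/20}.
\end{equation}
This lets us pass one level at the cost of a constant. To pass many levels, we claim that if $\xi\ge0$ is determined by the two versions of the subtree at $v_l$, then
\begin{equation}\label{eq:smooth}
d^{l'-l}\,\E[\xi\omega_{l'}]\le C\,\E[\xi\omega_l^+]\qquad\text{for }1\le l\le l'\le j.
\end{equation}
We may assume that $\xi$ is bounded. For $k\ge l$, let $\nu_k=\E[\xi(\delta_{R_k'}-\delta_{R_k})]$. The side subtrees are independent of everything below them on the path, so $d\,\nu_{k+1}=\Aa'_{\pi^{(k)}}\nu_k$. By \eqref{eq:count},
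\[
\|\nu_l\|\le2\,\E\Bigl[\xi\sum_{i\ge i_l}e^{R_l'(i)-2i}\Bigr]\le C\,\E[\xi\omega_l^+].
\]
Now let $\Phi(R)=W(R)\sum_ie^{-3i}R(i)$. Expanding the product shows that $|\int\Phi\,d\nu|\le C\|\nu\|$. Since $R_k\le R_k'$, we also have $\Phi(R_k')-\Phi(R_k)\ge\omega_k$. So $\E[\xi\omega_{l'}]\le C\|\nu_{l'}\|$, and \eqref{eq:smooth} follows from \eqref{eq:product}. The same function $\Phi$ gives the first of the two bounds
\begin{equation}\label{eq:start}
\E\,\omega_0\le C\epsilon,\qquad\E[U_0'\,\omega_0]\le C\,\Gamma(\Mm').
\end{equation}
The second follows from $W(R)\le Ce^{\size(R)/4}$.

\emph{Step 4: summing up.} Expand $S$ in \eqref{eq:change}, and consider the term containing $c_l\,2^{l-l'}e^{Y_{l'}/500}$. Work down from level $j$. At the levels $j$, $l'$, $l$, and $1$, some of which may coincide, apply \eqref{eq:crude} and \eqref{eq:local}. Between them, apply \eqref{eq:smooth}, taking $\xi$ to be the product of the factors at lower levels. At level $0$, apply \eqref{eq:start}. The contribution of this term to \eqref{eq:russo} is at most $C2^{l-l'}\epsilon(1+\Gamma_{l-1}(z))$. In the same way, the terms containing $U_0'$ contribute at most $C\Gamma(\Mm')$ in total. Thus
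\[
\frac d{dz}\Gamma_j(z)\le C\,\Gamma(\Mm')+C\epsilon\sum_{l<j}(1+\Gamma_l(z)).
\]
This also holds with $j$ replaced by any smaller nonnegative integer. Since $j\epsilon\le c$, Gronwall's inequality applied to $\max_{l\le j}\Gamma_l(z)$ proves (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:time}]
We first bound $G(k)=1+\max_{l\le k}\Gamma(\Mm_l^0)$, which is finite by Lemma~\ref{lem:block}(i). Let $k$ be large and $1\le j\le c'k$, where $c'$ is a small constant. By Proposition~\ref{prop:orbits}, we can apply Lemma~\ref{lem:block}(ii) to $\Mm=\Mm_{k-j}^0$ and $\Mm'=\Mm_k^0$ with $\epsilon=C/k$. Since $\Aa^l\Mm=\Mm^0_{k-j+l}$ has height at most $k$, we get $\Gamma(\Mm_{k+j}^0)\le CG(k)$. Hence $G(\lfloor(1+c')k\rfloor)\le CG(k)$, and $G$ grows at most polynomially.

Next, suppose that $\min(k,K-k)$ is larger than a suitable constant. Apply Lemma~\ref{lem:block}(ii) to $\Mm=\Mm_k^0$ and $\Mm'=\Mm_k^\theta$, with $j=\lfloor c'\min(k,K-k)\rfloor$. This gives
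\[
\Gamma(\Mm^\theta_{k+j})\le C\bigl(\Gamma(\Mm_k^\theta)+G(K)\bigr).
\]
For other values of $k$, advance one level with Lemma~\ref{lem:block}(i). We have $\Gamma(\Mm_0^\theta)\le C$, and we go from height $0$ to height $K$ in $O(\log(2+K))$ steps. This proves the proposition.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:cover}]
We first verify \eqref{eq:step} on $\TT_d^n$. Let $v$ have height $K+1$, and let $v'$ be a child of $v$. Make $v'$ a sink, and replace the subtrees at the other children by copies of $\Mm_K^\theta$, with $\theta$ from Proposition~\ref{prop:orbits}. This can only delay the first visit to $v'$. By Lemma~\ref{lem:LLN}, $v'$ is visited with probability at least $1-2e^{-B}$. As in Step~2 above, all $D$ departures from $v$ occur by time $D+e^D\sum_cU_c$. By \eqref{eq:Dbound}, Proposition~\ref{prop:time}, and Markov's inequality, this is at most $n^C$ with probability at least $1-e^{-B}$. So \eqref{eq:step} holds with $L=n^C$.

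Call a nonroot vertex $u$ \emph{fertile} if $\tau_u(x)\le8Ln$ for at least a quarter of the leaves $x$ of $T(u)$. By Proposition~\ref{prop:spread}, this has probability at least $1/3$. Let $r=\lceil1.1\log_dn\rceil$ and $J=\lceil4\log_dn\rceil$. Disjoint subtrees are independent. So by a Chernoff bound and a union bound, the following holds with high probability.
\begin{enumerate}
\item[(a)] For each nonroot $w$ of height at least $J$, at least a quarter of $T_r(w)$ is fertile.
\end{enumerate}

Say that a nonroot vertex $w$ of height $k\ge J$ is \emph{active} once at least $1/16$ of the leaves of $T(w)$ have been visited. Its \emph{targets} are the vertices within distance $2.5\log_dn$ of $w$, together with all its descendants if $k=J$.

A walk from $w$ hits a given target within $n^5$ steps with probability at least $n^{-2.6}$. For a nearby target, it can follow the geodesic. For a descendant when $k=J$, it hits the target before the parent of $w$ with probability at least $1/(J+1)$, and the expected time to hit the parent is $2|T(w)|-1=O(n^4)$.

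Applying Lemma~\ref{lem:walk} in $n^4$ successive time intervals shows that a walk from a leaf of $T(w)$ hits $w$ within $12n^5$ steps with probability at least $n^4d^{-k}/8$. By Lemma~\ref{lem:explore}, the probability that $w$ is active at time $t$ while a given target is unvisited at time $t+13n^5$ is at most $\exp(-\mu n^{1.4}/128)$. So with high probability,
\begin{enumerate}
\item[(b)] if $w$ is active at a time $t\le e^n$, then all its targets are visited by time $t+13n^5$.
\end{enumerate}

To get started, let $\ell=\lfloor\log_dn\rfloor$. With high probability the initial frog reaches depth $\ell+1$ within $n$ steps. Let $x_1,\dots,x_\ell$ be the ancestors, at depths $1,\dots,\ell$, of the first vertex it reaches at that depth. Let $w_i$ be a child of $x_i$ off this path. Given the path of the initial frog, consider the events that $w_i$ is fertile and that a frog born at $x_i$ takes its first step to $w_i$. They are independent and have probability at least $1/15$. So with high probability some $w_i$ is active by time $n+1+8Ln$. By (b), all vertices of depth $r+1$ are visited within $13n^5$ more steps.

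Suppose that all vertices of depth $l+r$ have been visited, where $1\le l\le n-J$. By (a), every vertex of depth $l$ is active within $8Ln$ more steps. By (b), all vertices of depth $l+r+1$ are visited $13n^5$ steps later. When $l=n-J$, all the leaves are visited as well. The total time is polynomial in $n$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:cover}]
Consider an infinite subtree with one entering frog. Let $u_j$ be the probability that a given vertex $j$ levels below the top is visited. We show that $u_j$ decays exponentially.

The expected number of departures from a vertex is the same in every direction. So the expected number $\beta$ of entries into a given grandchild of the top equals the expected number of exits from a given child. Counting the departures from the top gives
\[
(d+1)\lambda(\pi^*)=1+\mu+d\beta.
\]
Hence $\beta=1-1/e+o(1)<1$. Now process the entries into the subtree of a grandchild one at a time, in the path construction. Given the effect of the earlier entries, the next one meets a frog model in which some vertices have been emptied. So it leads to a new visit to a given vertex $j$ levels further down with probability at most $u_j$. This gives $u_{j+2}\le\beta u_j$. Choose $j=O(\log n)$ with $u_j\le n^{-6}$.

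Let $x_0,\dots,x_n$ be a path from the root of $\TT_d^n$ to a leaf, and let $1\le i\le n/2-j$. By reversibility, the expected number of visits to $x_i$ by time $n^2$ is $O(n^2)$. So with probability $1-O(n^{-2})$, there are at most $n^4$ entries into $T(x_i)$ by then. For $n/2$ steps after the first visit to $x_i$, the process in $T(x_i)$ can be coupled with one in an infinite subtree. In the infinite subtree, $n^4$ entering frogs lead to a visit to $x_{i+j}$ with probability at most $n^4u_j\le n^{-2}$.

Thus with probability $1-O(n^{-2})$, the first visit to $x_{i+j}$ occurs either after time $n^2$ or at least $n/2$ steps after the first visit to $x_i$. Apply this for $i=1,1+j,1+2j,\dots$. With probability $1-O(1/n)$, the cover time is at least a constant times $n^2/\log n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cusp}]
The quantity $V(\mu)$ is the mean of $R(1)$ for an infinite subtree. By Lemma~\ref{lem:critical}, $V(\mu_c)=\lambda(\pi^*)<\infty$. The proof of that lemma shows that $R(1)=\infty$ with positive probability when $\mu$ escapes. So by monotonicity, $V(\mu)=\infty$ for all $\mu>\mu_c$.

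For $\mu$ slightly below $\mu_c$, let $\pi^\mu\in\Kk$ be the response law of an infinite subtree. It is fixed by the operator at density $\mu$. Each exit is caused by finitely many frogs, so $\pi^\mu\to\pi^*$ in norm as $\mu\uparrow\mu_c$. Let $x,w$ be the coordinates of $\pi^\mu$, let $x',w'$ be those of its image under the critical operator, and put $\gamma=(\mu_c-\mu)/d$. By Lemma~\ref{lem:limit}(ii), $x'-x=\Theta(\gamma)$ and $\|w'-w\|=O(\gamma)$. Then \eqref{eq:w} gives $\|w\|=O(x^2+\gamma)$, and \eqref{eq:x} with $\rho=1$ gives $x^2=\Theta(\gamma)$. Since $\lambda(\zeta^*)$ is close to $1$,
\[
V(\mu_c)-V(\mu)=|x\lambda(\zeta^*)+\lambda(w)|=\Theta(\sqrt\gamma).\qedhere
\]
\end{proof}

\appendix
\section{Proof of Proposition~\ref{prop:spread}}\label{sec:appendix}

We use the path construction, and begin with two standard facts.

\begin{lemma}\label{lem:explore}
For each vertex $x$ holding sleeping frogs, let $\mathcal E_x$ be a set of paths that a walk from $x$ follows with probability $p_x$. Let $A_t$ be the set of these vertices that are visited by time $t$. The probability that $\sum_{x\in A_t}p_x\ge\Lambda$, but no frog born at any $x\in A_t$ follows a path in $\mathcal E_x$, is at most $e^{-\mu\Lambda}$. If $\sum_{x\in A_\infty}p_x=\infty$, then a.s.\ infinitely many woken frogs follow such paths.
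\end{lemma}

\begin{proof}
Reveal the frogs one vertex at a time, in order of first visit. The next vertex $x$ is determined by what has been revealed, and its frogs are independent of this. So multiplying, at each step, by $e^{\mu p_x}$ times the indicator that no frog at $x$ follows a path in $\mathcal E_x$ gives a martingale of mean one. The first claim follows from the maximal inequality, and the second from the conditional Borel--Cantelli lemma.
\end{proof}

\begin{lemma}\label{lem:walk}
A walk from $x\in T_k(w)$ hits $w$ within $12k$ steps with probability at least $d^{-k}/4$.
\end{lemma}

\begin{proof}
Consider the walk on $\mathbb Z$ from $0$ that steps up with probability $d/(d+1)$. It never becomes negative with probability at least $1/2$, and it hits $k$ in expected time at most $3k$. So with probability at least $1/4$, it hits $k$ within $12k$ steps without becoming negative. Reversing the drift multiplies the probability of each such path by $d^{-k}$. Forced upward steps at leaves only increase these probabilities.
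\end{proof}

The proof below uses the subtrees hanging off a path as sources of frogs that drive the infection along it. This idea comes from \cite[Lemma~4.1]{HJJshape} and \cite{HJJcover}.

\begin{proof}[Proof of Proposition~\ref{prop:spread}]
Constants in this proof are absolute. Put $L'=8L$. We use induction on $j=\dist(v,x)$, the case $j=0$ being trivial. Let $v=v_0,\dots,v_j=x$ be the path from $v$ to $x$, and for $0\le i<j$ let
\[
s_i=\min_{l\le i}\tau_{v_l}(v_{i+1}),\qquad y_i=\min(i+1,j-i).
\]
Then $\tau_v(x)\le\sum_is_i$, and $\P[s_i>L]\le\delta$ by \eqref{eq:step}. We claim that
\begin{equation}\label{eq:tail}
\P[s_i>16L'y]\le Cy^{-3}\qquad\text{for integers }1\le y\le y_i.
\end{equation}

Let $r=\lfloor\log y/(2\log d)\rfloor\le i$, and consider $i-r\le l\le i$. For each child $c\ne v_{l+1}$ of $v_l$, define its \emph{weight} to be zero if no frog born at $v_l$ takes its first step to $c$. Otherwise, its weight is
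\[
\sum_{k<y}d^{-k}\,\bigl|\{x'\in T_k(c):\tau_c(x')\le L'k\}\bigr|.
\]
The weights are independent and lie in $[0,y]$. Since $1-e^{-m}\ge1/5$, the inductive hypothesis shows that they have mean at least $y/10$. Call $v_l$ \emph{good} if its weights sum to at least $dy/30$. By a Chernoff bound, this fails with probability at most $e^{-cd}$, independently for different $l$. So for large $d$, the probability that none of $v_{i-r},\dots,v_i$ is good is at most $e^{-cd(r+1)}\le y^{-3}$.

A walk from $T_k(c)$ hits $c$ within $12k$ steps with probability at least $d^{-k}/4$. It then goes directly to $v_{i+1}$ with probability at least $(d+1)^{-r-2}$. For large $d$ we have $(d+1)^r\le y^{0.6}$ and $\mu d/(d+1)^2\ge1/5$. Apply Lemma~\ref{lem:explore} to the process defining $\tau_{v_l}$. The probability that $v_l$ is good and $\tau_{v_l}(v_{i+1})>16L'y$ is at most $\exp(-y^{0.4}/600)$. Summing over the $r+1$ values of $l$ proves \eqref{eq:tail}.

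Let $\Sigma=\sum_{y\ge1}\min(\delta,Cy^{-3})$, which tends to $0$ with $\delta$. Each value of $y_i$ occurs at most twice, so the probability that $s_i>16L'y_i$ for some $i$ is at most $2\Sigma$. Also
\[
\E[s_i;\ s_i\le16L'y_i]\le L+16L'(\delta+\Sigma).
\]
For small enough $\delta$, we have $2\Sigma\le1/4$ and the last expression is at most $L'/4$. Markov's inequality now gives $\P[\tau_v(x)>L'j]\le1/2$, which completes the induction.
\end{proof}

\end{document}
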